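\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\eps}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\dd}{\mathrm d}
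\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\CI}{C^\infty}
\newcommand{\CIc}{C^\infty_{\rm c}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\pfstep}[1]{\smallskip\noindent$\bullet$\ \textit{#1}}

\begin{document}

\title{Gluing small black holes into initial data sets with symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hintz proved that a small rescaling of an asymptotically flat vacuum data set can be glued into a neighborhood $\cU$ of a point $\fp$ of another vacuum data set, leaving the latter unchanged outside $\cU$, if $\cU$ carries no Killing initial data (KIDs). We find the exact condition for gluing into arbitrarily small neighborhoods, in all dimensions $n\geq3$ and for every cosmological constant. Only \emph{causal} KIDs matter. If $\cU$ carries none, every asymptotically flat data set can be glued in, with polyhomogeneous dependence on the scale. If there is one near $\fp$, whether timelike or null at $\fp$, no data set of positive mass can be glued into a small neighborhood of $\fp$. The second statement rests on a local coercivity estimate for the canonical energy and on a new bound for the twist of a causal Killing field near its null points.
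\end{abstract}

\maketitle

\section{Introduction}
\label{SI}

Fix $n\geq3$ and $\Lambda\in\R$. For a pair $z=(\gamma,k)$ of a Riemannian metric and a symmetric 2-tensor on an $n$-manifold $X$, put
\begin{equation}
\label{EqP}
 P(z):=\bigl(R_\gamma-|k|^2+(\tr k)^2-2\Lambda,\ 2\dv(k-\gamma\tr k)\bigr)\,\dd{\rm vol}_\gamma.
\end{equation}
We call $z$ \emph{vacuum} if it solves the constraint equations $P(z)=0$. Throughout, $z$ is smooth and vacuum, and $L$ is the linearization of $P$ at $z$. A \emph{KID} on an open set $\cU\subset X$ is a pair $\xi=(N,Y)$ of a function and a vector field with $L^*\xi=0$. KIDs are the lapses and shifts of Killing vector fields of the spacetime development \cite{Mon,BC}. We call a KID \emph{causal} if it is nonzero and
\[
 N\geq|Y|\quad\text{at every point of }\cU.
\]

Hintz \cite{H} studied the following problem. Let $\cU$ be a neighborhood of $\fp\in X$, and let $(\hat\gamma,\hat k)$ be asymptotically flat vacuum data, such as those of a boosted Kerr black hole. One looks for vacuum data $z_\eps$ which equal $z$ outside $\cU$, tend to $z$ away from $\fp$ as $\eps\searrow0$, and approach the $\eps$-rescaling of $(\hat\gamma,\hat k)$ at distance $O(\eps)$ from $\fp$. If they exist, we say that $(\hat\gamma,\hat k)$ \emph{can be glued into} $\cU$; see Definition~\ref{DefFam}. Hintz proved that this is the case if $\cU$ carries no nonzero KID. This condition is generic \cite{BCS}, but it fails whenever the background has a local symmetry. Some condition is needed: by the positive mass theorem, no black hole can be glued into a bounded region of Minkowski space. We determine the right one.

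\begin{thm}[Main result, rough version]
\label{ThmI}
For every point $\fp\in X$, the following dichotomy holds.
\begin{enumerate}
\item If no neighborhood of $\fp$ carries a causal KID, then every asymptotically flat vacuum data set can be glued into every neighborhood of $\fp$.
\item Otherwise, there is a neighborhood of $\fp$ into which no asymptotically flat vacuum data set with future timelike ADM energy-momentum can be glued.
\end{enumerate}
\end{thm}

For instance, a small black hole can be glued into Kerr data in any connected region which meets the black hole interior. The corresponding result of \cite[Theorem~6.2]{H} allows the constraints to fail inside the black hole; ours does not. On the horizon of an extremal Kerr black hole, both alternatives occur. See \S\ref{SA}.

\subsection{Context}

Localized deformations of initial data go back to Corvino \cite{Cor}, Corvino--Schoen \cite{CS} and Chru\'sciel--Delay \cite{CD}. In their method, the KIDs form the cokernel of the linear problem. Hintz's later spacetime construction \cite{H2} assumes either the absence of local Killing fields or a noncompact Cauchy hypersurface.

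Each KID imposes a quadratic condition on perturbations \cite{Mon,AMM}. The quadratic form in question is the canonical energy of Hollands--Wald \cite{HW}. The idea of using it to overcome the cokernel is due to Czimek--Rodnianski \cite{CR}, and was developed in the spacelike setting by Mao--Oh--Tao \cite{MOT}; both work with nearly flat data. The existence half of our theorem applies this idea on an arbitrary background, using high frequency waves in the manner of \cite{CB}. In related work, Touati--Wan \cite{TW} use oscillations to remove the cokernel of the linearized scalar curvature, and Hirsch--Huang \cite{HH} show that data whose lapse-shift pair is spacelike somewhere do not minimize the ADM mass.

The obstruction is a local positive mass theorem. Its closest predecessors are the second variation argument of Brill--Deser \cite{BD} at Minkowski space, and the scalar curvature rigidity of small static domains due to Brendle--Marques \cite{BM} and Qing--Yuan \cite{QY}. We need to allow for a singular perturbation, for a shift, and for null points of the Killing field, where the energy loses ellipticity. For the last point we prove a twist estimate by a blow-up argument. Such arguments were used for timelike Killing fields by Anderson \cite{And} and Chen \cite{Chen}.\footnote{Null points of causal Killing fields are also studied in \cite{HH}. We do not use the strong maximum principle stated there: our arguments must cover fields which are null on a hypersurface and timelike off it, as in \eqref{EqExtreme}.}

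\subsection{Gluing and the canonical energy}

Put $m:=\frac{n-2}{2}$, and let $\fe$ be the Euclidean metric. As in \cite{H}, let $\hat K\subset\R^n$ be compact and smoothly bounded with connected complement. Let $0<\delta<n-2$. A solution $(\hat\gamma,\hat k)$ of the constraints with cosmological constant $0$ on $\R^n\setminus\hat K^\circ$ is \emph{asymptotically flat of order $\delta$} if $\hat\gamma-\fe$ and $|\hat x|\hat k$ are polyhomogeneous in $|\hat x|^{-1}$, with exponents of real part greater than $\delta$.

Fix normal coordinates $x$, $|x|\leq r_1$, centered at $\fp$. If $\delta>m$, the ADM energy $\mathsf E$ and momentum $\mathsf P$ are defined, and we set
\begin{equation}
\label{EqQ}
\begin{split}
 \cQ(\xi)&:=\lim_{R\to\infty}\int_{|\hat x|=R}\bigl(N(\fp)(\pa_j\hat\gamma_{ij}-\pa_i\hat\gamma_{jj})+2Y^j(\fp)(\hat k_{ij}-\hat k_{ll}\delta_{ij})\bigr)\frac{\hat x^i}{R}\,\dd S\\
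 &=2(n-1)|\mathbb S^{n-1}|\bigl(N(\fp)\mathsf E+Y(\fp)\cdot\mathsf P\bigr).
\end{split}
\end{equation}
In Theorem~\ref{ThmI}(2) it is understood that $\delta>m$. For a pair $u=(h,q)$ of symmetric 2-tensors, write $[u]_\alpha:=|x|^{|\alpha|}(|\pa^\alpha h|+|x||\pa^\alpha q|)$. Put $\hat u_\eps:=((\hat\gamma-\fe)(x/\eps),\eps^{-1}\hat k(x/\eps))$.

\begin{definition}[Gluing families]
\label{DefFam}
A \emph{gluing family supported in $\cU$} consists of vacuum data $z_\eps$ on $X\setminus\eps\hat K^\circ$, for $\eps$ in a set accumulating at $0$, with $\supp(z_\eps-z)\subset\cU$, and such that for some $a,R_0>0$ and all $\alpha$,
\begin{equation}
\label{EqFam}
 [z_\eps-z-\hat u_\eps]_\alpha\leq C_\alpha\eps^a\qquad(R_0\eps\leq|x|\leq r_1).
\end{equation}
It is \emph{polyhomogeneous} if it is defined for all small $\eps>0$ and is a total family with boundary data $(\hat\gamma,\hat k)$ and $z$ in the sense of \cite[Definition~4.17]{H}.
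\end{definition}

The last condition means that $\gamma_\eps-\gamma$ and $(\eps^2+|x|^2)^{1/2}(k_\eps-k)$ are polyhomogeneous on the blow-up of $[0,\eps_\sharp)\times X$ at $(0,\fp)$. They tend, at positive rates, to $0$ at the lift of $\eps=0$ and to $\hat\gamma-\fe$ and $\la\hat x\ra\hat k$ at the front face. This implies \eqref{EqFam}. We use Hintz's theorem in the following form.

\begin{thm}[{\cite[Theorem~5.2]{H}}]
\label{ThmH}
Suppose that $\cU\ni\fp$ is smoothly bounded, connected and precompact, and carries no nonzero KID. Then any $(\hat\gamma,\hat k)$ of order $\delta$ admits a polyhomogeneous gluing family supported in $\cU$, with $[z_\eps-z]_\alpha\leq C_\alpha(\eps/|x|)^\delta$ for $R_0\eps\leq|x|\leq r_1$.
\end{thm}

\begin{thm}[Main result, precise version]
\label{ThmMain}
Let $\fp\in X$.
\begin{enumerate}
\item\label{ItEx} Let $\cU\ni\fp$ be open and connected, and let $(\hat\gamma,\hat k)$ be of order $\delta$. Assume that
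\begin{enumerate}
\item[(a)] $\cU$ carries no causal KID, or
\item[(b)] $\delta>m$, and $\cQ(\xi)<0$ for every causal KID $\xi$ on $\cU$.
\end{enumerate}
Then there is a polyhomogeneous gluing family supported in $\cU$. Away from $\fp$ it satisfies $z_\eps-z=O(\eps^b)$ in $\CI$. Here $b=m$ if $\delta>m$; otherwise $b\in(0,\delta/2)$ is arbitrary.
\item\label{ItObs} Let $\xi$ be a causal KID on a neighborhood of $\fp$. There is $r_0>0$, depending only on $z,\xi,\fp$, such that no $(\hat\gamma,\hat k)$ of order $\delta>m$ with $\cQ(\xi)>0$ admits a gluing family supported in $\{|x|<r_0\}$.
\end{enumerate}
\end{thm}

A causal KID on a connected set has $N>0$ (Lemma~\ref{LemmaKID}). Thus $\mathsf E>|\mathsf P|$ implies $\cQ(\xi)>0$, and Theorem~\ref{ThmI} follows. Likewise, data with $\mathsf E<-|\mathsf P|$ can always be glued in.

\begin{rmk}[Scope]
The restriction to small neighborhoods in part~\eqref{ItObs} cannot be removed; see Remark~\ref{RmkLarge}. We do not classify the large neighborhoods which carry causal KIDs. Nor do we treat the borderline case in which $\cQ\leq0$ on all causal KIDs with equality for one of them; it does not arise for timelike ADM energy-momentum. Part~\eqref{ItObs} uses the bounds \eqref{EqFam} in the neck region, but not polyhomogeneity.
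\end{rmk}

Both parts come from one balance law. To leading order, the charge $\eps^{n-2}\cQ(\xi)$ of the small body and the canonical energy $E_\xi$ of the surrounding perturbation must add up to zero. Waves at a point where $\xi$ is spacelike can carry energy of either sign, and this gives part~\eqref{ItEx}. For causal $\xi$, the energy is positive modulo gauge on small balls, and this gives part~\eqref{ItObs}.

\subsection*{Outline of the paper}
In \S\ref{SC} we collect facts about the constraints map. Part~\eqref{ItEx} is proved in \S\ref{SG}. In \S\ref{SK} we prove the twist and coercivity estimates, and in \S\ref{SO} we deduce part~\eqref{ItObs}. Kerr backgrounds are treated in \S\ref{SA}.

\section{The constraints map and its second variation}
\label{SC}

We write $\fk(\cU)$ for the space of KIDs on $\cU$, $\la\xi,F\ra=\int NF_1+F_2(Y)$ for the natural pairing, and $B_r=\{|x|<r\}$. For $u=(h,q)$, put $\|u\|_1:=\|h\|_{H^1}+\|q\|_{L^2}$.

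\subsection{Killing initial data}

\begin{lemma}[Basic properties]
\label{LemmaKID}
Let $\cU\ni\fp$ be open and connected.
\begin{enumerate}
\item A KID on $\cU$ is determined by its 1-jet at any point.
\item A causal KID on $\cU$ has $N>0$ everywhere.
\item Every compact subset of $\cU\setminus\{\fp\}$ lies in a smoothly bounded connected open set $\Omega\Subset\cU\setminus\{\fp\}$ for which the restriction map $\fk(\cU)\to\fk(\Omega)$ is bijective.
\end{enumerate}
\end{lemma}
\begin{proof}
The equation $L^*\xi=0$ expresses $\nabla^2\xi$ linearly in terms of $(\xi,\nabla\xi)$, with coefficients depending smoothly on a finite jet of $z$; see \cite[Lemma~4.3]{H}. So the 1-jet of $\xi$ is parallel for a smooth connection, which gives (1). If $N\geq|Y|$ and $N$ vanishes at a point, then $N$ and $Y$ vanish there to second order. This gives (2).

For (3), exhaust $\cU\setminus\{\fp\}$ by smoothly bounded connected sets $\Omega$. By (1), the spaces $\fk(\Omega)$ stabilize to $\fk(\cU\setminus\{\fp\})$. A parallel section on a punctured ball has limits along rays. These limits agree, because any two rays are joined by arbitrarily short arcs. The section thus coincides with one obtained by radial parallel transport from $\fp$, and extends smoothly. Hence $\fk(\cU\setminus\{\fp\})=\fk(\cU)$.
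\end{proof}

\subsection{The canonical energy}

For $\xi\in\fk(\cU)$ and $u\in\CIc(\cU)$ we have $\la\xi,Lu\ra=0$. The \emph{canonical energy} is
\[
 E_\xi(u):=-\tfrac12\la\xi,D^2P_z(u,u)\ra.
\]
We write $E(u)\in\fk(\cU)^*$ for the functional $\xi\mapsto E_\xi(u)$.

\begin{lemma}[Structure of the energy]
\label{LemmaE}
We have
\[
 E_\xi(h,q)=\int\Bigl(\frac N4|\nabla h|^2+N|q|^2+\la q,\nabla_Yh\ra+R_0+R_1+R_2\Bigr)\dd{\rm vol}_\gamma,
\]
where
\[
 R_0=-N\bigl(\tfrac12|\dv h|^2-\tfrac12\la\dv h,\dd\tr h\ra+\tfrac14|\dd\tr h|^2+(\tr q)^2\bigr)-(\tr q)\,Y(\tr h).
\]
The term $R_1$ is a universal linear combination of complete contractions of
\begin{equation}
\label{EqR1}
 \dd N\otimes h\otimes\nabla h,\qquad k\otimes h\otimes\nabla_Yh,\qquad Nk\otimes h\otimes q,\qquad\nabla Y\otimes h\otimes q.
\end{equation}
The term $R_2$ is a quadratic form in $h$ whose coefficients are linear in $N\,{\rm Riem}(\gamma)$, $N\Lambda$, $Nk\otimes k$ and $k\otimes\nabla Y$.
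\end{lemma}
\begin{proof}
For $z'=(\gamma',k')=z+u$, integration by parts shows that $-\la\xi,P(z')\ra$ is the difference of the values at $z'$ and at $z$ of
\[
 \int\Bigl(N\bigl(|k'|^2-(\tr k')^2-R_{\gamma'}+2\Lambda\bigr)+\la k'-\gamma'\tr k',\mathcal L_Y\gamma'\ra\Bigr)\dd{\rm vol}_{\gamma'}.
\]
Expand to second order in $u$. The scalar curvature gives $\frac N4|\nabla h|^2$ and the first three terms of $R_0$, by the usual second variation formula. The integrations by parts in that formula add terms $\dd N\otimes h\otimes\nabla h$ and curvature terms. The other terms follow directly, using that $\mathcal L_Yh-\nabla_Yh$ is a contraction of $\nabla Y\otimes h$.
\end{proof}

In particular, $E_\xi$ is continuous for $\|\cdot\|_1$.

\subsection{Solvability modulo KIDs}

We call a map between spaces of smooth sections \emph{smooth} if, for each $j$, as a map into $C^j$ it is locally the restriction of a $C^j$ map on an open subset of some $C^{j'}$. By Taylor's formula, smooth maps preserve the class of families which are polyhomogeneous in $\eps$ and converge as $\eps\searrow0$. (In such a family, all exponents except that of the constant term have positive real part.)

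The next result is the Corvino--Schoen and Chru\'sciel--Delay deformation theorem \cite{CS,CD}, with parameters. Let $\Omega\Subset X$ be smoothly bounded, open and connected. Let $S\subset\Omega$ be compact, and let $O\subset\Omega$ be open and nonempty. By Lemma~\ref{LemmaKID}(1), there is a linear map $\mathsf j\colon\fk(\Omega)^*\to\CIc(O)$ with $\la\xi,\mathsf jc\ra=c(\xi)$. We write $\CI_S$ and $\CI_{\overline\Omega}$ for smooth sections on $X$ supported in $S$ and $\overline\Omega$.

\begin{prop}[Projected solvability]
\label{PropSolv}
\leavevmode
\begin{enumerate}
\item If $F\in\CI_S$ annihilates $\fk(\Omega)$, there is $\phi\in\CI_{\overline\Omega}$ with $L\phi=F$ and $\|\phi\|_1\leq C\|F\|_{L^2}$.
\item On a neighborhood of $(z,0)$ in $\CI(\overline\Omega)\times\CI_S$, there are smooth maps $(w,F)\mapsto\phi\in\CI_{\overline\Omega}$ and $(w,F)\mapsto c\in\fk(\Omega)^*$ which vanish for $F=0$ and satisfy
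\[
 P(w+\phi)-P(w)+F=\mathsf jc.
\]
\end{enumerate}
\end{prop}
\begin{proof}
Let $\varrho$ be a boundary defining function of $\Omega$. Let $H^s_{00}$ be the Sobolev spaces based on $L^2(\dd{\rm vol}_\gamma)$ and the vector fields $\varrho^2\pa$. Then $e^{-1/\varrho}H^\infty_{00}\subset\CI_{\overline\Omega}$. Put $\varpi=e^{1/\varrho}\operatorname{diag}(\varrho^4,\varrho^2)$ and $\cL=\varpi Le^{-1/\varrho}$. The operator
\[
 \cL\cL^*\colon\mathcal X^s:=H^{s+2}_{00}\oplus H^{s+1}_{00}\to\mathcal Y^s:=H^{s-2}_{00}\oplus H^{s-1}_{00}
\]
is Fredholm, and it is Douglis--Nirenberg elliptic uniformly on the unit balls of $\varrho^{-4}\gamma$; see \cite[\S2.4 and the proofs of Propositions~4.10 and 4.14]{H}. It is formally self-adjoint, with kernel $\varpi^{-1}\fk(\Omega)$. Solving $\cL\cL^*v=\varpi F$, setting $\phi=e^{-1/\varrho}\cL^*v$, and taking $s=1$ in the estimate gives (1).

For (2), we solve
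\begin{equation}
\label{EqIFT}
 \varpi\bigl(P(w+e^{-1/\varrho}\cL^*v)-P(w)+F-\mathsf jc\bigr)=0
\end{equation}
for $c$ and for $v$ orthogonal to the kernel. For integers $s>\frac n2+3$, the left hand side is a smooth $\mathcal Y^s$-valued function of $v\in\mathcal X^s$, $c$, and $w,F\in C^s$. Its derivative in $(v,c)$ at $(0,0,z,0)$ is invertible. Apply the implicit function theorem for one such $s=s_0$.

If $w$ and $F$ are smooth, \eqref{EqIFT} is a quasilinear elliptic system with uniformly smooth coefficients on the unit balls. Schauder estimates (cf.\ \cite[Appendix~A]{H}) then bound all $\varrho^2\pa$-derivatives of $v$. Writing $P(w+\phi)-P(w)=\int_0^1DP_{w+t\phi}\,\phi\,\dd t$ makes \eqref{EqIFT} a linear elliptic equation with uniformly smooth coefficients, so $v\in\mathcal X^s$ for all $s$. The linearization of \eqref{EqIFT} at this solution is invertible for $s=s_0$, hence for all larger $s$ by elliptic regularity. The implicit function theorem for each $s$, together with uniqueness for $s=s_0$, gives smoothness.
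\end{proof}

\subsection{The charge of the small body}

Let $\delta>m$. Suppose that $z_\eps$ satisfies \eqref{EqFam} and is vacuum in a fixed neighborhood of $\fp$. Fix $\kappa>0$ with $2\kappa\leq a$ and $\kappa\leq1-\kappa/\delta$, and put
\begin{equation}
\label{EqScales}
 r_\eps:=\eps^{1-\kappa/\delta},\qquad\theta:=\kappa(1-m/\delta)\in(0,\kappa).
\end{equation}
Then $(\eps/r_\eps)^\delta=\eps^\kappa$, $r_\eps\leq\eps^\kappa$, and $\eps^\kappa r_\eps^m=\eps^{m+\theta}$. Let $\chi\in\CIc(B_2)$ equal $1$ on $B_1$. We remove the small body by setting
\begin{equation}
\label{EqFill}
 u_\eps:=(1-\chi(x/r_\eps))(z_\eps-z),
\end{equation}
extended by zero to $B_{r_\eps}$. Let $F_\eps$ equal $P(z+u_\eps)$ on $B_{2r_\eps}$ and $0$ elsewhere.

\begin{lemma}[Effective source]
\label{LemmaCharge}
The tensor $F_\eps$ is supported in $r_\eps\leq|x|\leq2r_\eps$. It satisfies $|\pa^\alpha F_\eps|\leq C_\alpha\eps^\kappa r_\eps^{-2-|\alpha|}$ and
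\[
 \la\xi,F_\eps\ra=\eps^{2m}(\cQ(\xi)+o(1)).
\]
\end{lemma}
\begin{proof}
By \eqref{EqFam}, $[u_\eps]_\alpha=O(\eps^\kappa)$, which gives the first bound. Let $L_0$ be the linearized constraints map at $(\fe,0)$. On the annulus, $F_\eps=L_0u_\eps+O(\eps^{2\kappa}r_\eps^{-2})$ and $\xi-\xi(\fp)=O(\eps^\kappa)$. Thus, up to $O(\eps^{2m+2\theta})$, $\la\xi,F_\eps\ra$ is the integral of $\xi(\fp)\cdot L_0u_\eps$ over $B_{2r_\eps}$. This is the flux integral in \eqref{EqQ} of $z_\eps-z$ through $|x|=2r_\eps$. Replacing $z_\eps-z$ by $\hat u_\eps$ costs $O(\eps^ar_\eps^{2m})=O(\eps^{2m+2\theta})$. Now rescale by $\eps$, and use that $r_\eps/\eps\to\infty$.
\end{proof}

\section{Gluing construction}
\label{SG}

\subsection{Waves with prescribed energy}

Let $\cU$ be open and connected. For a unit vector $\nu\in T_x\cU$, define $\ell_{x,\nu}\in\fk(\cU)^*$ by $\ell_{x,\nu}(\xi)=N(x)+\la Y(x),\nu\ra$.

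\begin{lemma}[Localized waves]
\label{LemmaWave}
Let $O\subset\cU$ be a neighborhood of $x$. Then $\ell_{x,\nu}$ lies in the closure of $\{E(u)\colon u\in\CIc(O),\ Lu=0\}$.
\end{lemma}
\begin{proof}
Take a small ball $\Omega\Subset O$ around $x$. On it, choose a function $\varphi$ without critical points with $\nabla\varphi(x)=\nu$. As $n\geq3$, there is a trace-free symmetric 2-tensor $\pi$ with $|\pi|=1$ and $\pi(\nabla\varphi,\cdot)=0$. For $A\in\CIc(\Omega)$ and large $\lambda$, put
\[
 u_\lambda=\bigl(\lambda^{-1}A\sin(\lambda\varphi)\pi,\ \tfrac12A|\dd\varphi|\cos(\lambda\varphi)\pi\bigr)+\operatorname{Re}\bigl(e^{i\lambda\varphi}(\lambda^{-2}h_1,\lambda^{-1}q_1)\bigr).
\]
The terms of size $\lambda$ in $Lu_\lambda$ vanish by the choice of $\pi$. The tensors $h_1$ and $q_1$ contribute to the terms of size $1$ through
\[
 |\dd\varphi|^2\tr h_1-h_1(\nabla\varphi,\nabla\varphi)\quad\text{and}\quad2i\bigl(q_1(\nabla\varphi,\cdot)-(\tr q_1)\dd\varphi\bigr).
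\]
Both expressions are pointwise surjective. So we can choose $h_1,q_1$, supported in $\supp A$, such that $Lu_\lambda=O(\lambda^{-1})$ in $L^\infty$. Since $Lu_\lambda$ annihilates $\fk(\Omega)$, Proposition~\ref{PropSolv}(1) gives $\phi_\lambda\in\CIc(O)$ with $L(u_\lambda-\phi_\lambda)=0$ and $\|\phi_\lambda\|_1=O(\lambda^{-1})$.

The terms $R_0,R_1,R_2$ in Lemma~\ref{LemmaE} tend to zero on $u_\lambda$. Therefore
\[
 E_\xi(u_\lambda-\phi_\lambda)\longrightarrow\frac14\int A^2|\dd\varphi|^2\Bigl(N+\frac{\la Y,\nabla\varphi\ra}{|\dd\varphi|}\Bigr)\dd{\rm vol}_\gamma.
\]
Finally, let $A^2/4$ approximate the Dirac mass at $x$.
\end{proof}

\begin{lemma}[Prescribing the energy]
\label{LemmaCone}
Suppose that $c_0\in\fk(\cU)^*$ is positive on every causal KID. Then there are $u_1,\dots,u_J\in\CIc(\cU\setminus\{\fp\})$ with disjoint supports such that
\begin{equation}
\label{EqCone}
 Lu_i=0,\qquad\operatorname{span}\{E(u_i)\}=\fk(\cU)^*,\qquad\sum_iE(u_i)=c_0.
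\end{equation}
\end{lemma}
\begin{proof}
We claim that $c_0$ is an interior point of the convex cone generated by the $\ell_{x,\nu}$. Otherwise there is $\xi\neq0$ with $c_0(\xi)\leq0\leq\ell_{x,\nu}(\xi)$ for all $x,\nu$. This $\xi$ is causal, a contradiction.

Hence $c_0$ is interior to the cone generated by finitely many $\ell_{x_i,\nu_i}$. These span $\fk(\cU)^*$, and $c_0$ is a combination of them with strictly positive coefficients. Both properties persist under small perturbations of the functionals. We may thus assume that the $x_i$ are distinct and different from $\fp$, and then replace $\ell_{x_i,\nu_i}$ by $E(u_i)$ using Lemma~\ref{LemmaWave}. Rescaling the $u_i$ finishes the proof.
\end{proof}

\subsection{An auxiliary background}

\begin{lemma}[Extension without KIDs]
\label{LemmaAux}
For small $s>0$, there are vacuum data $z'$ on $B_{3s}$ which equal $z$ on $B_s$ and have no nonzero KID on $B_{2s}$.
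\end{lemma}
\begin{proof}
By Lemma~\ref{LemmaKID}(1), the $\ell_{x,\nu}$ with $s<|x|<2s$ span $\fk(B_{2s})^*$. Lemma~\ref{LemmaWave} thus gives solutions $u_i$ of $Lu_i=0$, with disjoint compact supports in this annulus, whose energies span $\fk(B_{2s})^*$. Put $u=\sum u_i$. Apply Proposition~\ref{PropSolv}(2) with $\Omega=\{s<|x|<4s\}$, $O=\{3s<|x|<4s\}$, $w=z+tu$ and $F=P(w)=O(t^2)$. We obtain $z_t=z+tu+O(t^2)$, vacuum on $B_{3s}$ and equal to $z$ on $B_s$.

Suppose that $z_t$ has a nonzero KID $\xi_t$ on $B_{2s}$ for a sequence $0\neq t\to0$. Normalize its 1-jet at $\fp$. By the ODE in the proof of Lemma~\ref{LemmaKID}, a subsequence converges locally uniformly to some $\xi\in\fk(B_{2s})\setminus\{0\}$. But then, for each $i$,
\[
 0=t^{-1}\la\xi_t,DP_{z_t}u_i\ra\longrightarrow\la\xi,D^2P_z(u,u_i)\ra=-2E_\xi(u_i).
\]
This forces $\xi=0$. So $z'=z_t$ works for small $t\neq0$.
\end{proof}

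\subsection{Proof of Theorem~\ref{ThmMain}(\ref{ItEx})}

Put $c_0=-\cQ$ if $\delta>m$, and $c_0=0$ otherwise. By assumption, $c_0$ is positive on all causal KIDs on $\cU$. Take $u_1,\dots,u_J$ as in \eqref{EqCone}. Note that $b<\delta$.

\pfstep{An approximate solution.} Take $z'$ as in Lemma~\ref{LemmaAux}, with $B_{4s}\subset\cU$. Theorem~\ref{ThmH} gives a gluing family $z'_\eps$ for the background $z'$. Let $\chi_0\in\CIc(B_s)$ equal $1$ near $\fp$, and put
\[
 w_\eps:=z+\chi_0(z'_\eps-z).
\]
The error $P(w_\eps)$ is supported in $\supp\dd\chi_0$. It is polyhomogeneous in $\eps$ and of size $O(\eps^\delta)$. We claim that
\begin{equation}
\label{EqOuter}
 \eps^{-2b}\la\xi,P(w_\eps)\ra\to c_0(\xi)\qquad(\xi\in\fk(\cU)).
\end{equation}
If $\delta\leq m$, this holds because $2b<\delta$. If $\delta>m$, define $u_\eps$ and $F_\eps$ as in \eqref{EqFill}, with $w_\eps$ in place of $z_\eps$. Then $P(z+u_\eps)=F_\eps+P(w_\eps)$ and $\la\xi,Lu_\eps\ra=0$. Therefore
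\[
 |\la\xi,F_\eps+P(w_\eps)\ra|\leq C\int_{|x|\geq r_\eps}\eps^{2\delta}|x|^{-2\delta-2}\,\dd x\leq C\eps^{2m+2\theta},
\]
and \eqref{EqOuter} follows from Lemma~\ref{LemmaCharge}.

\pfstep{Reduction to finite dimensions.} Let $S$ be the union of $\supp\dd\chi_0$ and the $\supp u_i$. Choose $\Omega\supset S$ as in Lemma~\ref{LemmaKID}(3). For $y\in\R^J$ near $\mathbf 1=(1,\dots,1)$, put
\[
 w_{\eps,y}:=w_\eps+\eps^b\sum_iy_iu_i.
\]
Since $Lu_i=0$, we have in $\CI_S$
\[
 P(w_{\eps,y})=P(w_\eps)+\tfrac12\eps^{2b}\sum_iy_i^2D^2P_z(u_i,u_i)+O(\eps^{3b}+\eps^{b+\delta}).
\]
Proposition~\ref{PropSolv}(2), with $w=w_{\eps,y}$ and $F=P(w)$, gives $\phi_{\eps,y}=O(\eps^\delta+\eps^{2b})$ and $c_{\eps,y}$ such that
\[
 P(w_{\eps,y}+\phi_{\eps,y})=\mathsf jc_{\eps,y}.
\]
Both are polyhomogeneous in $\eps$, smoothly in $y$. Pair this equation with $\xi\in\fk(\Omega)=\fk(\cU)$. As $\la\xi,L\phi_{\eps,y}\ra=0$ and $w_{\eps,y}-z=O(\eps^b)$ on $\overline\Omega$, we get
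\[
 c_{\eps,y}(\xi)=\la\xi,P(w_{\eps,y})\ra+O(\eps^{3b}+\eps^{b+\delta}).
\]
By \eqref{EqOuter}, the polyhomogeneous family of maps $\Gamma_\eps(y):=\eps^{-2b}c_{\eps,y}$ converges to
\[
 \Gamma_0(y)=c_0-\sum_iy_i^2E(u_i).
\]

\pfstep{Solution of the reduced equation.} By \eqref{EqCone}, $\Gamma_0(\mathbf 1)=0$ and $D\Gamma_0(\mathbf 1)$ is surjective. Restrict $y$ to an affine subspace through $\mathbf 1$ on which this derivative is bijective. By the implicit function theorem, each map $\Gamma$ close to $\Gamma_0$ has a unique zero near $\mathbf 1$, and the zero depends smoothly on $\Gamma$. So the zero $y(\eps)$ of $\Gamma_\eps$ is polyhomogeneous.

The data $z_\eps:=w_{\eps,y(\eps)}+\phi_{\eps,y(\eps)}$ are vacuum, and $z_\eps-z$ is supported in $\cU$. In a fixed neighborhood of $\fp$ they equal $z'_\eps$. Away from $\fp$, $z_\eps-z$ is polyhomogeneous in $\eps$ and of size $O(\eps^b)$. This is the desired family.\qed

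\begin{rmk}[Large neighborhoods]
\label{RmkLarge}
The hypotheses on $\cU$ entered only through \eqref{EqCone}. Let $(X,\gamma)$ be the Ricci-flat Riemannian Schwarzschild 4-manifold, with $k=0$ and $\Lambda=0$. Every local KID has constant lapse, and $(1,0)$ is a timelike KID. This metric is linearly unstable: there is a compactly supported transverse-traceless $h$ with $E_{(1,0)}(h,0)<0$ \cite[\S8]{DK}. Then $L(h,0)=0$, and $E_\xi(h,0)$ is a negative multiple of $N$.

Let $\fp\notin\supp h$, and let $\cU$ be connected and contain $\fp$ and $\supp h$. Then $E(h,0)$ and the $\ell_{x,\nu}$ with $x\notin\supp h$ generate all of $\fk(\cU)^*$ as a convex cone. The proof of Lemma~\ref{LemmaCone} thus gives \eqref{EqCone} for every $c_0$. Every asymptotically flat data set can therefore be glued into this $\cU$.
\end{rmk}

\section{The energy of a causal Killing field}
\label{SK}

Fix a causal KID $\xi=(N,Y)$ on a ball $B$ around $\fp$. Then $N>0$. The KID equations say that the Killing development
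\begin{equation}
\label{EqDev}
 g=-N^2\dd t^2+\gamma_{ij}(\dd x^i+Y^i\dd t)(\dd x^j+Y^j\dd t)\quad\text{on }\R_t\times B
\end{equation}
satisfies ${\rm Ric}(g)=\frac{2\Lambda}{n-1}g$ and induces $z$ on $t=0$ \cite{BC}. We identify $\xi$ with $\pa_t=N\mathbf n+Y$, where $\mathbf n$ is the future unit normal. Put
\[
 f:=-g(\xi,\xi)=N^2-|Y|^2\geq0.
\]
We speak of the \emph{timelike case} if $f(\fp)>0$, and of the \emph{null case} if $f(\fp)=0$. In the null case $Y\neq0$ near $\fp$, and we put
\[
 \nu:=Y/|Y|,\qquad\cD:=\nu^\perp\subset TX,\qquad\omega:=\dd Y^\flat|_{\cD}.
\]
Here and below, $\flat$ denotes the metric dual 1-form.

\subsection{The twist near a null point}

Since $f\geq0$ is smooth, $|\dd f|\leq C\sqrt f$ near $\fp$. The Einstein equations force the same bound for the twist $\omega$.

\begin{prop}[Twist estimate]
\label{PropTwist}
In the null case, $|\omega|\leq C\sqrt f$ near $\fp$.
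\end{prop}
\begin{proof}
\pfstep{Structure equations.} Let $e_1,\dots,e_{n-1}$ be an orthonormal frame of $\cD$, and let $Z=(\mathbf n-\nu)/(N+|Y|)$. All of these are independent of $t$, and
\[
 g^{-1}=\sum_Ae_A\otimes e_A-\xi\otimes Z-Z\otimes\xi+fZ\otimes Z.
\]
On $t$-independent functions, $Z$ acts as $-\nu/N$. We identify it with this vector field on $X$. The $Z$-component of $[e_A,e_B]$ is a smooth multiple of $\omega_{AB}$. Write $\pa_\perp$ for the collection of the $e_A$, and put
\[
 f':=Zf,\qquad\cR:=|\omega|+|f'|+|\pa_\perp f'|+|\pa_\perp f|+f.
\]

The 2-form $\Theta=\dd\xi^\flat$ satisfies $\Theta(e_A,e_B)=\omega_{AB}$ and $\Theta(\xi,\cdot)=\dd f$. Bochner's formula reads $\Box_gf=-\frac12\Theta_{ab}\Theta^{ab}-\frac{4\Lambda}{n-1}f$. Modulo smooth linear combinations of $f$ and $\pa_\perp f$, we have $\Box_gf\equiv\sum e_A^2f+f'^2$ and $\Theta_{ab}\Theta^{ab}\equiv|\omega|^2-2f'^2$, where $|\omega|^2=\sum_{A,B}\omega_{AB}^2$. Hence, with smooth coefficients $c^A$ and $c$,
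\begin{equation}
\label{EqStr1}
 \sum_Ae_A^2f=-\tfrac12|\omega|^2+c^Ae_Af+cf.
\end{equation}
Moreover,
\begin{equation}
\label{EqStr2}
 \sum_Ae_A^2f'=O(|\pa_\perp^2f|+\cR),\qquad e_{[A}\omega_{BC]}=O(\cR),\qquad\sum_Ae_A\omega_{AB}=O(\cR).
\end{equation}
The first of these is $Z$ applied to \eqref{EqStr1}. The second follows from $\dd\dd Y^\flat=0$. For the third, put $\beta=\Theta(\cdot,e_B)$. Since $\nabla^a\Theta_{ab}$ is a multiple of $\xi_b$ and $e_B\perp\xi$, we have $\dv_g\beta=\frac12\Theta^{ab}(\dd e_B^\flat)_{ab}$. This is $O(\cR)$ because $\dd e_B^\flat(\xi,\cdot)=0$. On the other hand, $\beta$ is dual to
\[
 \sum_A\omega_{AB}e_A-(e_Bf)Z+f\beta(Z)Z-\beta(Z)\xi,
\]
whose divergence is $\sum_Ae_A\omega_{AB}+O(\cR)$.

\pfstep{Rescaling.} Work in a small closed ball around $\fp$, and let $d$ be the distance to its boundary. For $0<\mu<1$, put
\[
 W_\mu:=\frac{|\omega|+|\pa_\perp f'|}{\sqrt{f+\mu}}+\frac{|\pa_\perp f|}{f+\mu}.
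\]
It suffices to bound $d\,W_\mu$ independently of $\mu$. Suppose this fails along a sequence of $\mu$, and let $x_\mu$ maximize $d\,W_\mu$. Put $\ell=1/W_\mu(x_\mu)$ and $\lambda^2=f(x_\mu)+\mu$. Then $\ell/d(x_\mu)\to0$, and $W_\mu\leq2/\ell$ on the ball of radius $d(x_\mu)/2$ around $x_\mu$. Since $W_\mu\leq C(f+\mu)^{-1/2}$, we also have $\lambda\leq C\ell$.

Define $\Psi(y)=\exp(\ell y^Ae_A)x_\mu$ for $y\in\R^{n-1}$. The following bounds hold locally uniformly in $y$. Integrating $|\pa_\perp\log(f+\mu)|\leq2/\ell$ along $s\mapsto\Psi(sy)$ gives $f+\mu\simeq\lambda^2$ on the image of $\Psi$. Hence $\cR=O(\lambda/\ell)$ there, and the functions
\[
 \mathsf f=\frac{f+\mu}{\lambda^2},\qquad\mathsf v=\frac{\ell\pa_\perp f}{\lambda^2},\qquad\mathsf g=\frac{f'}{\lambda},\qquad\mathsf w=\frac{\ell\pa_\perp f'}{\lambda},\qquad\mathsf B=\frac{\ell\omega}{\lambda}
\]
are bounded there. Denote their collection by $\mathsf U$. The definitions also give $Z\mathsf U=O(1/\lambda)$.

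The variation field $J(s)=\pa_{y^A}(\Psi(sy))$ has size $O(\ell)$ and vanishes at $s=0$. It satisfies
\[
 \tfrac{\dd}{\dd s}Y^\flat(J)=\dd Y^\flat(\ell y^Be_B,J)=O\bigl(\ell^2|\omega|+\ell|Y^\flat(J)|\bigr).
\]
So $Y^\flat(J)=O(\ell\lambda)$, and
\[
 \pa_{y^A}\Psi=\ell(\delta_A^B+O(\ell))e_B+O(\ell\lambda)Z.
\]
Regarding $\mathsf U$ as a function of $y$, we conclude that $\ell e_A\mathsf U=\pa_{y^A}\mathsf U+O(\ell)(1+|\pa_y\mathsf U|)$.

\pfstep{The limit.} Up to errors $O(\ell)(1+|\pa_y\mathsf U|)$, the following equations hold on $\R^{n-1}$:
\begin{equation}
\label{EqLimit}
\begin{gathered}
 \dd\mathsf f=\mathsf v,\qquad\dd\mathsf g=\mathsf w,\qquad\dd\mathsf v=0,\qquad\dd\mathsf w=0,\qquad\dd\mathsf B=0,\\
 \dv\mathsf v=-\tfrac12|\mathsf B|^2,\qquad\dv\mathsf w=0,\qquad\dv\mathsf B=0.
\end{gathered}
\end{equation}
The equations for $\dd\mathsf v$ and $\dd\mathsf w$ follow from
\[
 [e_A,e_B]f=O(|\pa_\perp f|+|\omega||f'|),\qquad[e_A,e_B]f'=O(\cR).
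\]
The last four equations follow from \eqref{EqStr1} and \eqref{EqStr2}. For $\dv\mathsf w$, note that $\ell^2\lambda^{-1}\pa_\perp^2f=\lambda\,\ell\pa_\perp\mathsf v$ and $\lambda\leq C\ell$.

The principal part of \eqref{EqLimit} has constant coefficients and injective symbol. Apply the Calder\'on--Zygmund inequality to a cutoff of $\mathsf U$, and absorb the term $O(\ell)|\pa_y\mathsf U|$. This bounds $\mathsf U$ in $W^{1,p}_{\rm loc}$ for each $p<\infty$. A subsequence thus converges locally uniformly to a solution of \eqref{EqLimit} on $\R^{n-1}$. The limit satisfies $\mathsf f>0$, $|\mathsf g|\leq C\sqrt{\mathsf f}$, and $|\mathsf B|+|\mathsf w|+|\mathsf v|=1$ at $y=0$.

The components of $\mathsf B$ are harmonic, so the spherical means of $|\mathsf B|^2$ are nondecreasing. If $\mathsf B\not\equiv0$, the equation $\sum\pa_A^2\mathsf f=-\frac12|\mathsf B|^2$ drives the spherical means of $\mathsf f$ to $-\infty$. Hence $\mathsf B=0$. By Liouville's theorem, the positive harmonic function $\mathsf f$ is constant. Then $\mathsf g$ is bounded and harmonic, so it is constant too. Thus $\mathsf v=\mathsf w=0$, a contradiction.
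\end{proof}

\subsection{A G\aa rding inequality}
\label{SsGarding}

For small $\sigma>0$, replace $(\gamma,k,\Lambda,x)$ by $(\sigma^{-2}\gamma,\sigma^{-1}k,\sigma^2\Lambda,x/\sigma)$, and normalize $\xi$ by $N(\fp)=1$. On $\overline{B_3}$, the quantities $\gamma-\fe$, $k$, $\pa N$, $\pa Y$ and $\Lambda$ are then $O(\sigma)$ in every $C^j$. In the null case, also $\nabla\nu=O(\sigma)$, and Proposition~\ref{PropTwist} becomes
\begin{equation}
\label{EqTwist}
 |\omega|\leq C\sigma\sqrt f.
\end{equation}
Constants $c,C>0$ are independent of $\sigma$. Unmarked norms are $L^2$ norms. For an open set $A$, $H^{-1}(A)$ is the dual of $H^1_0(A)$ with the norm $\|\pa\cdot\|$; by default $A=B_3$.

For $u=(h,q)$, put
\[
 q^+:=q+\frac1{2N}\nabla_Yh,\qquad\|u\|_\xi^2:=\int_{B_3}\bigl(|q^+|^2+|\nabla h|^2-N^{-2}|\nabla_Yh|^2\bigr)\,\dd{\rm vol}_\gamma.
\]
In the timelike case, this controls $\|\nabla h\|^2$. In the null case, it controls $\sum_A\|\nabla_{e_A}h\|^2+\|\sqrt f\,\nabla_\nu h\|^2$. In both cases $\|u\|_\xi\leq C\|u\|_1$.

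\begin{lemma}[Poincar\'e and Hardy inequalities]
\label{LemmaHardy}
For small $\sigma$, all $u\in\CIc(B_3)$, and $0<\eta<1$,
\[
 \|h\|+\|q\|_{H^{-1}}\leq C\|u\|_\xi,\qquad\||x|^{-1+\eta}h\|\leq C_\eta\|u\|_\xi.
\]
\end{lemma}
\begin{proof}
The timelike case is classical. In the null case, we may assume that $e_1=\pa_1+O(\sigma)$ in $C^1$. Integrating $\dv(x^1|h|^2e_1)$ gives $\|h\|\leq C\|\nabla_{e_1}h\|$. The bound for $q$ follows from the definition of $q^+$.

Let $x_\cD$ be the orthogonal projection of $x^i\pa_i$ to $\cD$. Since $n-1\geq2$,
\[
 \dv(|x|^{-2+2\eta}x_\cD)\geq2\eta|x|^{-2+2\eta}-C|x|^{-1+2\eta}.
\]
Multiply by $|h|^2$, integrate by parts, and use the Cauchy--Schwarz inequality and the bound for $\|h\|$.
\end{proof}

We shall use the gauge condition $\cC u=0$, where
\[
 \cC u:=(\tr q,\ \dv h-\tfrac12\dd\tr h).
\]

\begin{lemma}[G\aa rding inequality]
\label{LemmaGarding}
For small $\sigma$ and all $u\in\CIc(B_3)$,
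\[
 c\|u\|_\xi^2\leq E_\xi(u)+C\bigl(\|\cC u\|^2+\|Lu\|_{H^{-1}}^2\bigr).
\]
\end{lemma}
\begin{proof}
The first component of $Lu$ is
\[
 \dv(\dv h-\tfrac12\dd\tr h)-\tfrac12\dv\dd\tr h,
\]
plus terms of order zero in $u$ whose coefficients are $O(\sigma)$ in $C^1$. Pair it with $\tr h$ and use Lemma~\ref{LemmaHardy}. This gives
\begin{equation}
\label{EqS}
 \cS:=\|\dv h\|+\|\dd\tr h\|+\|\tr q\|\leq C\bigl(\|\cC u\|+\|Lu\|_{H^{-1}}+\sigma\|u\|_\xi\bigr).
\end{equation}
The first three terms in Lemma~\ref{LemmaE} add up to $N|q^+|^2+\frac N4(|\nabla h|^2-N^{-2}|\nabla_Yh|^2)$. Their integral is at least $c\|u\|_\xi^2$. Also $|\int R_0|\leq C\cS^2$ and $|\int R_2|\leq C\sigma\|u\|_\xi^2$. In view of \eqref{EqS}, it remains to show that
\begin{equation}
\label{EqR1Est}
 \Bigl|\int R_1\Bigr|\leq C\sigma(\|u\|_\xi^2+\cS^2).
\end{equation}

This is immediate in the timelike case. In the null case, substitute $q=q^+-\frac{|Y|}{2N}\nabla_\nu h$ in \eqref{EqR1}. Terms containing $q^+$ or $\nabla_{e_A}h$ satisfy \eqref{EqR1Est}. What remains is $\int\mathsf b(h,\nabla_\nu h)$, for a bilinear form $\mathsf b$ which is $O(\sigma)$ in $C^1$.

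Let $\Pi$ be the orthogonal projection onto trace-free symmetric 2-tensors on $\cD$. The tensor $(1-\Pi)\nabla_\nu h$ is determined by $\nu(\tr h)$ and by
\[
 (\nabla_\nu h)(\nu,\cdot)=\dv h-\sum_A(\nabla_{e_A}h)(e_A,\cdot).
\]
So its norm is at most $C(\cS+\|u\|_\xi)$. Hence the parts of $\mathsf b$ with $1-\Pi$ in either slot satisfy \eqref{EqR1Est}; for the first slot, integrate by parts along $\nu$.

Finally, consider $\mathsf b$ on the range of $\Pi$. Such tensors are trace-free and annihilate $\nu$. The only contractions in \eqref{EqR1} which survive are therefore of the form
\[
 \mathsf b(h,h')=\mathsf b_0\la h,h'\ra+\sum_{A,B,C}\mathsf b_{AB}h_{BC}h'_{AC}.
\]
Here $\mathsf b_{AB}$ is a combination, with bounded scalar coefficients, of $k_{AB}$, $\nabla_AY_B$ and $\nabla_BY_A$. Its antisymmetric part is thus a bounded multiple of $\omega_{AB}$. After integration by parts, the symmetric part of $\mathsf b$ contributes $O(\sigma)\|h\|^2$. By \eqref{EqTwist}, the antisymmetric part contributes at most $C\sigma\|h\|\|\sqrt f\,\nabla_\nu h\|$. This proves \eqref{EqR1Est}.
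\end{proof}

\subsection{Coercivity modulo gauge}

Let $V=(T,W)$ be a pair of a function and a vector field, compactly supported in $B_3$ and small in $C^1$. Embed $B_3$ into the spacetime \eqref{EqDev} by
\[
 x\mapsto(0,x)+T\mathbf n+W.
\]
Let $\Phi(V)$ be the induced data, and let $\xi_V$ be the lapse and shift of $\pa_t$. Then $\Phi(V)$ is vacuum and has the KID $\xi_V$. The metric and $\xi_V$ are smooth functions of $(x,V,\pa V)$. The second fundamental form is affine in $\pa^2V$, with coefficients of the same kind. The linearization $G=D\Phi(0)$ is
\[
 G(T,W)=(\mathcal L_W\gamma+2Tk,\ \nabla^2T+\mathcal L_Wk+O(\sigma)T),
\]
and $LG=0$.

Differentiating $\la\xi_{sV},DP_{\Phi(sV)}u\ra=0$ at $s=0$ gives $\la\xi,D^2P_z(GV,u)\ra=-\la\dot\xi_V,Lu\ra$, where $\dot\xi_V$ is linear in $(V,\pa V)$. In particular $E_\xi(GV)=0$, and for all $u,V\in\CIc(B_3)$,
\begin{equation}
\label{EqGauge}
 |E_\xi(u-GV)-E_\xi(u)|\leq C\|V\|_{H^2}\|Lu\|_{H^{-1}}.
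\end{equation}

For $0<r<1$, put $\rho=(|x|^2+r^2)^{1/2}$, and define weighted norms by
\[
 |v|_{j,\beta}:=\sum_{|\alpha|\leq j}\sup\rho^{|\alpha|-\beta}|\pa^\alpha v|,\qquad|(h,q)|_{j,\beta}:=|h|_{j,\beta}+|q|_{j,\beta-1}.
\]

\begin{prop}[Local coercivity]
\label{PropCoer}
There are $\sigma>0$ and $\tau\in(0,\frac14)$ with the following property. For $\frac\tau2\leq t<t'\leq\tau$, there is a linear map $\cV$, taking smooth $u$ supported in $\overline{B_t}$ to smooth $V$ supported in $\overline{B_{t'}}$, such that
\begin{align}
\label{EqCoer}
 c\|u-G\cV u\|_\xi^2&\leq E_\xi(u)+C\|Lu\|_{H^{-1}}\|u\|_1,\\
\label{EqWeighted}
 |(\cV u,\pa\cV u)|_{j,\beta}&\leq C_{j,\beta}|u|_{j+2,\beta}\qquad(-m\leq\beta<0).
\end{align}
The constants may depend on $t,t'$, but not on $u$ or $r$.
\end{prop}
\begin{proof}
Until the last step, constants are independent of $\tau$ unless indicated otherwise. Identify vector fields and 1-forms using $\gamma$. Then $\cA:=\cC G$ is the componentwise Laplacian of $\gamma$ plus a first order operator with $O(\sigma)$ coefficients. For small $\sigma$, we can thus solve
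\[
 \cA V=\cC u\ \text{ in }B_3,\qquad V|_{\pa B_3}=0,\qquad\|V\|_{H^2}\leq C\|u\|_1.
\]
Put
\[
 (h^\sharp,q^\sharp):=u-GV,\qquad\cN:=\|h^\sharp\|+\|q^\sharp\|_{H^{-1}},\qquad\cE:=\|V\|_{H^2(B_3\setminus B_1)}.
\]

\pfstep{Estimates outside the support.} On $A=B_3\setminus\overline{B_t}$, we have $GV=-(h^\sharp,q^\sharp)$ and $\cA V=0$. Second derivatives of $W$ are linear combinations of first derivatives of $\pa_iW_j+\pa_jW_i$. Hence
\[
 \|\pa^2V\|_{H^{-1}(A)}\leq C\cN+C\sigma\|V\|_{H^1(A)}.
\]
Ne\v cas' inequality \cite{Nec} on a bounded connected Lipschitz domain bounds the $H^1$ distance from $V$ to the affine maps by $\|\pa^2V\|_{H^{-1}}$. As $V=0$ on $\pa B_3$, it gives $\|V\|_{H^1(A)}\leq C_\tau\|\pa^2V\|_{H^{-1}(A)}$, uniformly for $t\in[\frac\tau2,\tau]$. If $\sigma$ is small in terms of $\tau$, we obtain
\begin{equation}
\label{EqExt}
 \|V\|_{H^1(A)}\leq C_\tau\cN,\qquad\|\pa^2V\|_{H^{-1}(A)}\leq C\cN.
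\end{equation}

Now use the rescaled Ne\v cas inequality on $A'=\{\tau<|x|<2\tau\}$. It gives an affine map $V_0$, with coefficients of size at most $C_\tau\cN$, such that
\[
 \|\pa(V-V_0)\|_{L^2(A')}+\tau^{-1}\|V-V_0\|_{L^2(A')}\leq C\cN.
\]
Let $\psi$ be a cutoff at scale $\tau$ which vanishes near $\overline{B_\tau}$ and equals $1$ near $|x|\geq2\tau$. Put $\tilde V=V_0+\psi(V-V_0)$. Then
\[
 \cA\tilde V=(1-\psi)\cA V_0+[\cA,\psi](V-V_0)
\]
is supported in $B_{1/2}$ and has $L^1$ norm at most $(C_\tau\sigma+C\tau^m)\cN$. The Dirichlet Green's matrix of $\cA$ is smooth off the diagonal, uniformly in $\sigma$. As $\tilde V=V$ outside $B_{1/2}$, we conclude that
\begin{equation}
\label{EqFar}
 \cE\leq(C\tau^m+C_\tau\sigma)\cN.
\end{equation}

\pfstep{Coercivity.} Let $\chi_1\in\CIc(B_3)$ equal $1$ near $\overline{B_1}$, and put
\[
 u':=u-G(\chi_1V)=(h^\sharp,q^\sharp)+G((1-\chi_1)V)\in\CIc(B_3).
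\]
Then $\|\cC u'\|\leq C\cE$. By Lemma~\ref{LemmaHardy}, $\cN\leq C\|u'\|_\xi+C\cE$. Choose first $\tau$ and then $\sigma$ small. By \eqref{EqFar}, we get $\cN\leq C\|u'\|_\xi$, and $\cE$ is as small a multiple of $\|u'\|_\xi$ as we wish. So the term $\|\cC u'\|^2$ in Lemma~\ref{LemmaGarding} can be absorbed. We also have $Lu'=Lu$ and $\|Lu\|_{H^{-1}}\leq C\|u\|_1$. Together with \eqref{EqGauge}, this gives
\[
 c\|u'\|_\xi^2\leq E_\xi(u)+C\|Lu\|_{H^{-1}}\|u\|_1.
\]

\pfstep{Definition of $\cV$.} Fix these $\tau$ and $\sigma$. Let $\chi_2\in\CIc(B_{t'})$ equal $1$ near $\overline{B_t}$, and set $\cV u:=\chi_2V$. The function $\chi_1-\chi_2$ has compact support in $A$. By \eqref{EqExt} and interior regularity,
\[
 \|(\chi_1-\chi_2)V\|_{H^2}\leq C\cN\leq C\|u'\|_\xi.
\]
Thus $\|u-G\cV u\|_\xi\leq C\|u'\|_\xi$, which proves \eqref{EqCoer}.

The Green's matrix of $\cA$ and its $x$-derivatives are $O(|x-y|^{1-n})$. Since $-n<\beta-1<-1$, we have
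\[
 \int_{B_3}|x-y|^{1-n}\rho(y)^{\beta-1}\,\dd y\leq C_\beta\rho(x)^\beta
\]
uniformly in $r$. This gives \eqref{EqWeighted} for $j=0$. For $j>0$, apply rescaled interior estimates to $(V,\pa V)$ on the balls $B(x,\rho(x)/10)$.
\end{proof}

\section{The obstruction}
\label{SO}

We now prove Theorem~\ref{ThmMain}\eqref{ItObs}. Fix $\sigma,\tau$ as in Proposition~\ref{PropCoer}, and put $r_0=\sigma\tau/2$. Suppose that $\cQ(\xi)>0$ and that a gluing family supported in $\{|x|<r_0\}$ exists. Rescale as in \S\ref{SsGarding}, and write $\eps$ for $\eps/\sigma$. The family is then supported in $B_{\tau/2}$. Define $\kappa,\theta,r_\eps,u_\eps,F_\eps$ by \eqref{EqScales} and \eqref{EqFill}, so that
\[
 P(z+u_\eps)=F_\eps\quad\text{on }B_3.
\]

The perturbation $u_\eps$ may be much larger than $\eps^m$, so the cubic terms in $P$ cannot be ignored at once. We show that it can be made smaller, step by step, by moving the background slice in the spacetime \eqref{EqDev}.

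Use the weighted norms with $r=r_\eps$. For $\eps$-dependent tensors, write $v\prec\eps^b\rho^\beta$ if $|v|_{j,\beta}=O(\eps^{b-\eta})$ for all $j$ and all $\eta>0$. For numbers, $A\prec\eps^b$ means $A=O(\eps^{b-\eta})$ for all $\eta>0$. Since $\eps\leq\rho\leq4$, arbitrarily small powers of $\rho$ can be ignored in this notation. In particular, \eqref{EqWeighted} also applies with $\beta=0$. Also $\int_{B_3}\rho^{-n}\prec1$, and $\|v\|_{H^{-1}}\leq C\|\rho v\|$ by Hardy's inequality.

Consider the following statement.

\smallskip
\begin{itemize}
\item[$(I_b)$] There are $t\in[\frac\tau2,\tau)$ and smooth $\eps$-dependent $V,u$ supported in $\overline{B_t}$ such that
\[
 z+u_\eps=\Phi(V)+u,\qquad(V,\pa V)\prec\eps^\kappa,\qquad u\prec\eps^\kappa,\qquad u\prec\eps^b\rho^{-m}.
\]
\end{itemize}
By \eqref{EqFam}, $(I_\kappa)$ holds with $V=0$. We show that $(I_b)$ is impossible for $b>m$, and that it implies $(I_{b+\theta/2})$ for $b\leq m$. This gives a contradiction after finitely many steps.

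\pfstep{The balance law.} Assume $(I_b)$. Then $\|u\|_1\prec\eps^b$, $\Phi(V)-z\prec\eps^\kappa$, and $\xi_V-\xi\prec\eps^\kappa$. Each term of $P$ contains at most two derivatives or factors of $k$ in total. Taylor expansion of $F_\eps=P(\Phi(V)+u)$ around the vacuum data $\Phi(V)$ therefore gives
\begin{align*}
 F_\eps-Lu&\prec\eps^{b+\kappa}\rho^{-m-2},\\
 F_\eps-DP_{\Phi(V)}u-\tfrac12D^2P_z(u,u)&\prec\eps^{2b+\kappa}\rho^{-n}.
\end{align*}
By Lemma~\ref{LemmaCharge}, $F_\eps\prec\eps^{m+\theta}\rho^{-m-2}$. So the first line implies
\begin{equation}
\label{EqLu}
 \|Lu\|_{H^{-1}}\prec\eps^{m+\theta}+\eps^{b+\kappa}.
\end{equation}

Pair the second line with $\xi_V$. The linear term drops out, as $\xi_V$ is a KID of $\Phi(V)$. In the quadratic term, replacing $\xi_V$ by $\xi$ costs an error $\prec\eps^{2b+\kappa}$. Moreover, $\la\xi_V-\xi,F_\eps\ra\prec\eps^{2\kappa}r_\eps^{2m}=\eps^{2m+2\theta}$. By Lemma~\ref{LemmaCharge},
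\begin{equation}
\label{EqBalance}
 E_\xi(u)+\eps^{2m}(\cQ(\xi)+o(1))\prec\eps^{2b+\kappa}.
\end{equation}
If $b>m$, this contradicts $\cQ(\xi)\neq0$, because $E_\xi(u)\prec\eps^{2b}$.

\pfstep{Improving the gauge.} Let $b\leq m$. Choose $t'\in(t,\tau)$, and put $V'=\cV u$ and $u'=(h',q')=u-GV'$. By \eqref{EqWeighted}, both $(V',\pa V')$ and $u'$ are $\prec\eps^\kappa$ and $\prec\eps^b\rho^{-m}$. Since $\cQ(\xi)>0$, \eqref{EqBalance} gives $E_\xi(u)\leq C_\eta\eps^{2b+\kappa-\eta}$ for all $\eta>0$. Inserting this and \eqref{EqLu} into \eqref{EqCoer}, and using $\theta<\kappa$, yields
\[
 \|u'\|_\xi^2\prec\eps^{2b+\theta}.
\]

Fix $x$ in the support of $u'$, and rescale $B(x,\rho(x)/10)$ to the unit ball. By Lemma~\ref{LemmaHardy}, the $L^2$ norm of $h'$ on the rescaled ball is at most $C_\eta\eps^{b+\theta/2-\eta}\rho(x)^{-m}$, for all $\eta>0$. Every $C^J$ norm there is at most $C_{J,\eta}\eps^{b-\eta}\rho(x)^{-m}$. For fixed $j$, we have the interpolation inequality
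\[
 \|h'\|_{C^j}\leq C\|h'\|_{L^2}^{1-s}\|h'\|_{C^J}^s,\qquad\text{where }s\to0\text{ as }J\to\infty.
\]
It follows that $h'\prec\eps^{b+\theta/2}\rho^{-m}$. The same argument, using $\|q'^+\|\leq\|u'\|_\xi$, gives $q'^+\prec\eps^{b+\theta/2}\rho^{-m-1}$. Altogether,
\[
 u'\prec\eps^{b+\theta/2}\rho^{-m}.
\]

Finally, $z+u_\eps=\Phi(V+V')+u''$, where
\[
 u''=u'-\bigl(\Phi(V+V')-\Phi(V)-GV'\bigr).
\]
By the structure of $\Phi$, the term in parentheses is $\prec\eps^{2\kappa}$ and $\prec\eps^{b+\kappa}\rho^{-m}$. So $V+V'$ and $u''$ satisfy $(I_{b+\theta/2})$, with $t'$ in place of $t$. The proof of Theorem~\ref{ThmMain} is complete.\qed

\section{Applications}
\label{SA}

Let $X$ be a spacelike hypersurface in a Kerr or Kerr--(anti) de~Sitter spacetime of mass $\mathfrak m>0$ and specific angular momentum $\mathfrak a$, extended across its horizons. Let $(t,r,\vartheta,\phi)$ be Boyer--Lindquist coordinates, and put
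\[
 \mu(r)=(r^2+\mathfrak a^2)(1-\Lambda r^2/3)-2\mathfrak mr.
\]
The local Killing fields are spanned by $\pa_t$ and $\pa_\phi$, or by $\pa_t$ and the rotations if $\mathfrak a=0$. Below, ``positive mass'' means $\delta>m$ and $\mathsf E>|\mathsf P|$.

\begin{cor}[Gluing into Kerr]
\leavevmode
\begin{enumerate}
\item If a connected neighborhood $\cU$ of $\fp$ meets $\{\mu<0\}$, then every asymptotically flat data set can be glued into $\cU$. This applies to every neighborhood of a point on a nondegenerate horizon.
\item If $\mu>0$ at $\fp$, then no data set of positive mass can be glued into a sufficiently small neighborhood of $\fp$.
\item Let $\Lambda=0$ and $\mathfrak a=\mathfrak m$, and let $\fp$ lie on the horizon $r=\mathfrak m$. A data set of positive mass can be glued into every neighborhood of $\fp$ if and only if $\sin\vartheta(\fp)\geq\sqrt3-1$.
\end{enumerate}
\end{cor}
\begin{proof}
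Killing fields are tangent to the level sets of $r$, and these are spacelike where $\mu<0$. So in case (1) there is no causal KID on $\cU$. In case (2), the Killing field $(r(\fp)^2+\mathfrak a^2)\pa_t+\mathfrak a\pa_\phi$ is timelike at $\fp$.

In case (3), the horizon generator $\xi=2\mathfrak m\pa_t+\pa_\phi$ satisfies (cf.\ \cite{BH})
\begin{equation}
\label{EqExtreme}
 g(\xi,\xi)=\frac{(r-\mathfrak m)^2\bigl((r+\mathfrak m)^2\sin^2\vartheta-\mathfrak m^2(2-\sin^2\vartheta)^2\bigr)}{r^2+\mathfrak m^2\cos^2\vartheta}.
\end{equation}
If $\sin\vartheta(\fp)<\sqrt3-1$, then $\xi$ is causal near $\fp$, and the null case of Theorem~\ref{ThmMain}\eqref{ItObs} applies. Otherwise $\fp$ is off the axis, and the only Killing fields which are causal at $\fp$ are the multiples of $\xi$. By \eqref{EqExtreme}, $\xi$ is spacelike at points arbitrarily close to $\fp$. Such points can be found on $X$, since $\xi$ is transversal to $X$ and $g(\xi,\xi)$ is constant along its flow. So Theorem~\ref{ThmMain}\eqref{ItEx} applies.
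\end{proof}

\end{document}
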